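\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\langle\nu\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{assums}[theo]{Assumptions}
\numberwithin{equation}{section}

\begin{document}

\title[Global stability of scalar relaxation shocks]{Global stability and layer structure of multidimensional scalar relaxation shocks}
\author{Claude}
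\date{Autonomous unpublished manuscript}

\begin{abstract}
For symmetrizable, genuinely coupled relaxation systems with a scalar equilibrium model, we prove that a weak planar shock profile attracts every localized perturbation whose amplitude lies below a threshold fixed by the system. The perturbation may be arbitrarily large in $L^1$ and arbitrarily large compared with the shock. Convergence is uniform: to the profile itself in dimensions $d\ge3$, and up to an asymptotically flat deformation of the front for $d=2$. We assume no spectral stability, convexity, noncharacteristic condition or comparison principle. The proof rests on an interaction estimate for the direction of the space-time gradient. This estimate also bounds the total variation, uniformly in time and in the relaxation time $\tau$. It shows further that, for any configuration of weak shocks, the solution is resolved into planar profiles outside a space-time set of measure $O(\tau^2)$.
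\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study weak relaxation shocks in several space dimensions beyond the perturbative regime. The systems in question are
\begin{equation}\label{main}
U_t+\sum_{j=1}^dF^j(U)_{x_j}=\tau^{-1}Q(U),\qquad x=(x_1,\tilde x)\in\RR^d,
\end{equation}
with $U=(u,v)\in\RR\times\RR^r$, $F^j=(f^j,g^j)$ and $Q=(0,q)$. We work near a state $U_*$ at which $q=0$ and $q_v$ is invertible. The equilibria then form a curve $\cE(u)$, and the formal limit as $\tau\to0$ is the scalar law
\begin{equation}\label{relaxed}
u_t+\dv f_*(u)=0,\qquad f_*=f\circ\cE .
\end{equation}
A \emph{profile} is a classical solution $\bar U(x_1-st)$, or one with another spatial normal, having limits $U_\pm=\cE(u_\pm)$ with $u_+\neq u_-$. Weak profiles are constructed in \cite{Liu,YZ,MZ1}.

Kwon and Zumbrun \cite{KZ}, extending the viscous theory of \cite{Go,HoZ}, showed that spectrally stable, noncharacteristic weak profiles are nonlinearly stable. They obtained decay rates and a convection--diffusion equation for the front. See \cite{Kw} for equilibrium models that are systems, and \cite{MZ2} for spectral stability in one dimension. These nonlinear results concern perturbations that are small in $L^1$ and in a Sobolev space, with a threshold depending on the shock.

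Results for large perturbations \cite{FS,MN,KVW} use the special structure of scalar viscous equations or of monotone relaxation models. Monotonicity also underlies the theory of the limit $\tau\to0$ past shocks in \cite{KT,Na,AB}. A general system \eqref{main} has no such structure. Unless the matrices $dF^j$ commute, its linearization is not even well posed in $L^1$ \cite{Br}; compare \cite{Ra}. We use only the following form of the standard hypotheses of \cite{SK,Yo}.

\begin{assums}\label{ass}
\textup{(H0)} $F^j$ and $Q$ are smooth near $U_*$, $q(U_*)=0$, and $q_v(U_*)$ is invertible.

\textup{(A1)} There is a smooth, symmetric, positive definite $A^0(U)$ such that each $A^0dF^j$ is symmetric. At $U_*$, the symmetric part of $A^0dQ$ is negative semidefinite of rank $r$.

\textup{(A2)} For $\xi\in\RR^d\setminus\{0\}$, no eigenvector of $\sum\xi_jdF^j(U_*)$ lies in $\ker dQ(U_*)$.
\end{assums}

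A simple noncommuting example, with arbitrary flux $f$, is
$$u_t+\dv(f(u)+v)=0,\qquad v_t+\nabla u=-v/\tau .$$

Put $\ell=[d/2]+3$. Let $\|W\|_{k,\infty}$ and $\|W\|_{k,1}$ be the $L^\infty$ and $L^1$ norms of the function
$$
x\mapsto\Big(\tau^{-d}\sum_{|\alpha|\le k}\int_{|y-x|<\tau}|(\tau\partial)^\alpha W|^2dy\Big)^{1/2}.
$$
Thus $\|\cdot\|_{k,\infty}$ measures amplitude, and $\|\cdot\|_{k,1}$ is a form of the $L^1$ norm. Solutions are classical, continuous in time with values in $H^\ell_{loc}$.

Before stating the theorems, we explain the idea on the viscous equation $u_t+\dv f_*(u)=\Delta u$. All components of $V=\nabla_{t,x}u$ solve the same linear equation. Hence, with $\nu=V/|V|$,
$$
\partial_t|V|+\dv\big(f_*'(u)|V|\big)=\Delta|V|-|V||\nabla\nu|^2 .
$$
The last term measures the deviation from a planar traveling wave. If $\bar\nu$ is the direction of a profile, the excess $|V|-\bar\nu\cdot V$ obeys the same identity and is integrable for localized perturbations. The total deviation is therefore finite.

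For \eqref{main}, the solution operator over a long time step is a heat kernel plus a small error that changes sign. This error increases $\int|V|$ along steep exponential tails. It is linear in $V$, so smallness of the data does not remove it. However, a steep tail travels fast, and is thus detected by the time component of $\nu$. A bounded solution can produce such a tail only by turning $\nu$ at a place where $|V|$ is larger. The dissipation then pays for the error.

\begin{theo}[Global stability]\label{thmA}
Let Assumptions \ref{ass} hold, $d\ge2$ and $\tau=1$. There is $\eps>0$, depending only on the system and $U_*$, with the following property. Let $\bar U(x_1-st)$ be a profile, and suppose
$$
\|\bar U-U_*\|_{\ell,\infty}\le\eps,\qquad \|U_0-U_*\|_{\ell,\infty}\le\eps,\qquad\|U_0-\bar U\|_{\ell,1}<\infty .
$$
Then the solution with datum $U_0$ is global, and:

\textup{(i)} There is a $C^1$ function $\delta(\tilde x,t)$, defined for large $t$, such that
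$$
\sup_x\big|U(x,t)-\bar U(x_1-st-\delta(\tilde x,t))\big|+\sup_{\tilde x}|\nabla_{t,\tilde x}\delta|\to0\quad\text{as }t\to\infty .
$$

\textup{(ii)} If $d\ge3$, then $\sup_x|U(x,t)-\bar U(x_1-st)|\to0$ as $t\to\infty$. Moreover, for fixed $\bar U$, the supremum of this quantity over $t\ge0$ tends to zero with $\|U_0-\bar U\|_{\ell,1}$.
\end{theo}

The threshold $\eps$ does not shrink with the strength of the shock. The flux may be nonconvex, the shock may be sonic at an end state, and $s$ may be a characteristic speed of \eqref{main}.

\begin{theo}[Variation and shock layers]\label{thmB}
Let Assumptions \ref{ass} hold and $d\ge1$. There are $\eps,C>0$, independent of $\tau$, with the following property. Suppose $\|U_0-U_*\|_{\ell,\infty}\le\eps$ and $\|U_0-U_*\|_{\ell,1}<\infty$. Then the solution is global, and $\cV(t):=\|\nabla_{t,x}U(t)\|_{\ell-1,1}$ satisfies:

\textup{(i)} $\cV(t)\le C\cV(0)$ for all $t\ge0$.

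\textup{(ii)} Given $R,\mu>0$, let $\Sigma$ be the set of points $(t,x)$, $t\ge R\tau$, for which no profile and no constant equilibrium is uniformly within $\mu$ of $U$ on the space-time ball of radius $R\tau$ about $(t,x)$. Then
$$|\Sigma|\le C(R,\mu)\,\tau^2\,\cV(0).$$

\textup{(iii)} The entropy solution $u^0$ of \eqref{relaxed} with datum $u(0)$ satisfies
$$|U(t)-\cE(u^0(t))|_{L^1}\le C(\tau+\sqrt{\tau t})\,\cV(0).$$
\end{theo}

For example, let $a-u_*\in L^1\cap BV$ be small in $L^\infty$, and let $U_0=\cE(\phi_\tau*a)$ with $\phi_\tau$ a mollifier of width $\tau$. The hypotheses then hold for every $\tau$, and $\cV(0)\le C\,TV(a)$, where $TV(a)$ may be arbitrarily large. A shock layer occupies a set of measure of order $\tau$. The bound in (ii) is the measure of a $\tau$-neighborhood of a set of codimension two, such as the set where two shocks meet.

\subsection{Discussion and open problems}

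Among the problems raised in \cite{KZ} are the removal of the spectral and noncharacteristic hypotheses, and the description of shock layers as $\tau\to0$. Theorem \ref{thmA} dispenses with both hypotheses, and with smallness of the perturbation in $L^1$. Theorem \ref{thmB} describes the layers for all time, through the formation and interaction of shocks. For general systems, the limit $\tau\to0$ was set up in \cite{CLL} and justified for smooth limits in \cite{Yo}. For related recent work in one dimension, see \cite{BCS} on local patterns of viscous solutions and \cite{Ba} on nonlocalized damping estimates.

Several ingredients have precedents. Bianchini and Bressan \cite{BB} used $u_x$ and $u_t$ together to detect traveling waves in one dimension, and Bianchini \cite{Bi} did so for the Jin--Xin model. The spatial analogue of $|V||\nabla\nu|^2$ is familiar from \cite{StZ}. We eliminate the fast modes by a projection with memory, as in \cite{Zw}. Our amplitude bound propagates a concave two-point inequality, in the spirit of \cite{KNV}. We believe the main new point to be Proposition \ref{key}, which absorbs the negative part of the kernel in any dimension.

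The results have limits. We obtain no decay rate in Theorem \ref{thmA}, so it does not contain the rates of \cite{KZ}. For $d=2$ we do not prove that $\delta\to0$. Theorem \ref{thmB}(ii) is local: it does not match each profile with a jump of $u^0$, nor give an expansion like that of \cite{GMWZ}. We do not know whether solutions depend Lipschitz continuously on their data in $L^1$, uniformly in time. Large amplitudes, and equilibrium models that are systems, are outside the scope of the method.

\section{Preliminaries}

By scaling we take $\tau=1$. We also take $U_*=0$, and write $A^j=dF^j$ and $e_0=(1,0)\in\RR\times\RR^r$.

\subsection{Normal form}
Subtracting a multiple of $u$ from $v$, we arrange $dQ(0)e_0=0$. By (A1), $e_0$ then lies in the kernel of the symmetric part of $A^0dQ(0)$. Since $q_v$ is invertible, $A^0(0)$ is block diagonal. After a linear change of $v$ and multiplication of $A^0$ by a constant, $A^0(0)=I$. In the frame moving with velocity $f_*'(0)$,
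\begin{equation}\label{normal}
A^j(0)=\begin{pmatrix}0&b_j^T\\ b_j&D_j\end{pmatrix},\quad D_j=D_j^T,\qquad
dQ(0)=\begin{pmatrix}0&0\\0&-\Gamma\end{pmatrix},\quad \Gamma+\Gamma^T>0,
\end{equation}
and $f_*'(0)=0$. By (A2) the vectors $b_j$ are linearly independent. Hence the matrix $B=(b_j^T\Gamma^{-1}b_k)_{j,k}$ has positive definite symmetric part. Let $G$ be the time-one heat kernel of $\dv B\nabla$, and $\Pi=e_0e_0^T$.

We use the standard local theory of symmetrizable systems in uniformly local Sobolev spaces \cite{Ka}. Sufficiently small data give a unique solution on any prescribed finite time interval, bounded by a constant times the data. Propagation has finite speed, and the usual local energy estimates hold.

\subsection{Damping estimate}
Let $\eps_1$ be small and $k\in\{\ell-1,\ell\}$. We call the linear system
\begin{equation}\label{lin}
W_t+\sum_jA^j(U)W_{x_j}=\cC W
\end{equation}
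\emph{admissible of order $k$} if $U$ solves \eqref{main}, $\|U\|_{\ell,\infty}\le\eps_1$ and $\|\cC-dQ(0)\|_{k,\infty}\le C\eps_1$. There are two examples.

(E1) The linearization $W_t+\sum(A^j(U)W)_{x_j}=dQ(U)W$ is admissible of order $\ell-1$. It is solved by the derivatives of $U$, and it conserves the integral of the first component.

(E2) The difference of two solutions bounded by $\eps_1$ solves an admissible system of order $\ell-1$. The order is $\ell$ if one of the two is constant.

From now on we use the diffusive variables $hx$ and $h^2t$, with $h$ small, and call them again $x$ and $t$. The system becomes
$$U_t+h^{-1}\sum_jF^j(U)_{x_j}=h^{-2}Q(U).$$
The norms $\|\cdot\|_{k,\infty}$ and $\|\cdot\|_{k,1}$ keep their unscaled meaning. We write $H^k_h$ for the Sobolev space built on the derivatives $h\partial_x$.

\begin{lem}\label{step}
Let $h$ be small, and $\eps_1$ small depending on $h$. The propagator $S$ of an admissible system over a unit time interval satisfies, for all $\omega\in\RR^d$ with $|\omega|\le2$,
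$$
\big|e^{\omega\cdot x}(SW-G*\Pi W)\big|_{H^k_h}\le C\sqrt h\,\big|e^{\omega\cdot x}W\big|_{H^k_h}.
$$
\end{lem}

\begin{proof}
In the unscaled variables the time step is $h^{-2}$ and the weight is $e^{h\omega\cdot x}$. Let $Y=(y,Z)$ be the weighted solution, with $|Y(0)|_{H^k}=1$. It solves \eqref{lin} with $\cC$ replaced by $\cC+h\sum\omega_jA^j(U)$. Let $Y_0$ be the solution with the same datum when $U=0$ and $\cC=dQ(0)$. The energy estimate gives
$$|Y-Y_0|_{H^{k-1}}\le C(h)\eps_1\le h\qquad(t\le h^{-2}).$$
By Lemma \ref{symbol}, $|Y|_{H^{k-1}}\le C$ for these $t$. For $h^{-2}/2\le t\le h^{-2}$, the same lemma shows that $Y$ is within $Ch$ in $H^{k-1}$ of the weighted heat flow of $\Pi Y(0)$. The derivatives of that flow are $O(h)$ in $L^2$. Since $k\ge2$, we get $|\nabla^{k-1}Y|_{L^2}\le Ch$ for these later times.

It remains to bound $\nabla^kY$. Use the Kawashima-type functional
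$$
\mathsf E=\sum_{k-1\le|\alpha|\le k}\langle A^0(U)\partial^\alpha Y,\partial^\alpha Y\rangle+\theta\sum_{|\alpha|=k-1}\Big\langle\partial^\alpha Z,\sum_jb_j\partial_j\partial^\alpha y\Big\rangle .
$$
By \eqref{normal} and Moser's inequalities, up to errors $C(\eps_1+h)|Y|_{H^k}^2$, the time derivatives of the two sums are at most
$$
-c|\nabla^kZ|_{L^2}^2\qquad\text{and}\qquad-c|\nabla^ky|_{L^2}^2+C|\nabla^kZ|_{L^2}^2+C|\nabla^{k-1}Z|_{L^2}^2 .
$$
For small fixed $\theta$, $\mathsf E$ is therefore equivalent to $|\nabla^kY|^2_{L^2}+|\nabla^{k-1}Y|^2_{L^2}$, and
$$
\mathsf E'+c\,\mathsf E\le C|\nabla^{k-1}Y|^2_{L^2}+C(\eps_1+h)|Y|^2_{H^{k-1}} .
$$
Integration gives $\mathsf E(h^{-2})\le Ch$.
\end{proof}

\subsection{Reduction to a scalar equation with memory}
Let $\Lambda=\ZZ\times\RR^d$, with points $P=(n,x)$, product measure $dP$, and distance $|P-P'|=|n-n'|+|x-x'|$. Write $P'\preceq P$ if $n'\le n$, and $P'\prec P$ if $n'<n$. Put
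$$G(P,P')=1_{n=n'+1}G(x-x'),\qquad Gm(P)=\int G(P,P')m(P')\,dP'.$$
Let $[W](P)$ be the $H^k_h(B_1(x))$ norm of $W$ at time $n$. Fix a real $\chi\in C_c^\infty(B_1)$ with $\hat\chi(\xi)=1+O(|\xi|^{d+2})$, and let $\chi_\sigma=\sigma^{-d}\chi(\cdot/\sigma)$.

Constants $C$ and $c$ depend only on the system. Constants $C_*$ may also depend on the parameter $\eta$ below, but not on $\eps_1$.

\begin{prop}\label{reduce}
Given $\eta>0$, there are $\sigma,h>0$ such that the following holds for small $\eps_1$. For $n\le T$, let $S_n$ be the propagator of an admissible system of order $k$ on $[n-1,n]$. Let $W^n=S_nW^{n-1}+N^n$, with $W^n$ and $N^n$ uniformly bounded in $\|\cdot\|_{k,\infty}$. Put
$$m=\chi_\sigma*(e_0\cdot W),\qquad\cN(P)=\int_{P'\preceq P}e^{-2|P-P'|}[N](P')\,dP'.$$
Then
\begin{gather}
\chi_\sigma*W(P)=e_0\,Gm(P)+\int_{P'\prec P}\mathbf E(P,P')m(P')\,dP'+\mathbf R(P),\label{rep}\\
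|\mathbf E|+|\nabla_x\mathbf E|\le\eta e^{-2|P-P'|},\qquad|\mathbf R|+|\nabla\mathbf R|\le C_*\cN,\nonumber\\
[W](P)\le C_*\Big(\int_{P'\prec P}e^{-2|P-P'|}|m(P')|\,dP'+\cN(P)\Big).\label{slave}
\end{gather}
The kernel $\mathbf E$ depends only on the $S_n$. For systems \textup{(E1)}, its first component $E$ satisfies $\int E((n,x),P')\,dx=0$. For constant coefficients, it depends only on $P-P'$.
\end{prop}

\begin{proof}
Let $\pi W=\chi_\sigma*(e_0\cdot W)$, $\iota m=(\chi_\sigma*m)e_0$ and $\cQ_n=S_n(I-\iota\pi)$. Take $\sigma$ small and $\sqrt h\le\sigma^{d+2}$. In each weighted space of Lemma \ref{step}, $S_n$ has norm at most $C$. Since $1-\hat\chi(\sigma\zeta)^2=O(|\sigma\zeta|^{d+2})$ for $|\Im\zeta|\le2$, the norm of $\cQ_n$ is at most $C\sigma^{d+2}$. Iterating $W^n=S_n\iota m^{n-1}+\cQ_nW^{n-1}+N^n$ gives
$$
W^n=\sum_{n'<n}\cQ_n\cdots\cQ_{n'+2}S_{n'+1}\iota m^{n'}+\sum_{n'\le n}\cQ_n\cdots\cQ_{n'+1}N^{n'} .
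$$

Suppose an operator $\mathcal T$ has norm at most $a$ in all these spaces, and $Y$ is supported in $B_1(x')$. The choice $\omega=2(x-x')/|x-x'|$ gives
$$[\mathcal TY](x)\le Cae^{-2|x-x'|}|Y|_{H^k_h}.$$
By a partition of unity, this justifies the expansion for bounded sequences. It also proves \eqref{slave} and the bound on $\mathbf R$.

Now take $Y=\iota\delta_{x'}$, whose norm is at most $C\sigma^{-d/2}$. Pointwise evaluation of a mollification and its gradient costs a further factor $C\sigma^{-d/2-1}$. The terms with $n-n'\ge2$ thus have kernels bounded, together with their gradients, by
$$C\sigma^{-d-1}(C\sigma^{d+2})^{n-n'-1}e^{-2|x-x'|}.$$
For $n-n'=1$, Lemma \ref{step} shows that the kernel differs from $e_0\,\chi_\sigma*G*\chi_\sigma$, hence from $e_0G$, by $O(\sigma e^{-2|x-x'|})$ in $C^1$. Small $\sigma$ gives the bound on $\mathbf E$.

For (E1), the operators $S_n$ and $\iota\pi$ preserve the integral of the first component, so $\cQ_n$ annihilates it. This gives $\int E\,dx=0$.
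\end{proof}

We fix $\eta$ small enough for finitely many conditions below, none of which involves $C_*$. We then take $\eps_1$ so small that $C_*\eps_1\le\eta$ wherever this product occurs. Finally we choose $\eps$.

\section{Amplitude bounds}

\begin{prop}\label{amp}
If $\eps$ is small and $\|U_0\|_{\ell,\infty}\le\eps$, the solution is global and $\|U(t)\|_{\ell,\infty}\le C_*\sqrt\eps\le\eps_1$.
\end{prop}

\begin{proof}
Put $M=\sqrt\eps$ and $w=\chi_\sigma*u$, and extend $U$ by $0$ for $t<0$. Let
$$\varphi(m)=(1+\kappa)m-m^{3/2},$$
where $\kappa\ge\eta$ is a small constant. We prove by induction on $n$ that $U$ exists up to time $n$, is bounded by $\eps_1$, and that both functions $m=M\pm w$ satisfy
\begin{equation}\label{ind}
m>0,\qquad\Big|\log\frac{m(n,x)}{m(n-1,x)}\Big|\le C_1\kappa,\qquad m(n,x+y)\le\varphi(m(n,x))\quad(|y|\le1).
\end{equation}
Here $C_1\ge1$ is fixed in Step 2, and $C_1\kappa\le1/2$. The claim is clear for $n<0$. Assume it for $n<T$, and consider $m=M-w$; the other sign is symmetric. At times before $T$ we have $m<2M$ and
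\begin{equation}\label{temp}
m(P')\le Ce^{C_1\kappa|P-P'|}m(P).
\end{equation}

\emph{Step 1: an equation for $m$.} Apply Proposition \ref{reduce} to $W=\cE(M)-U$, with the system (E2) of order $\ell$. The only source is $N^0=-U_0=O(M^2)$. Since $m(n-1,x)\ge Me^{-n}$ for $n\ge0$, \eqref{slave} gives
$$[W](n,x)\le C_*m(n-1,x)\le C_*M\qquad(n<T).$$
By the local theory, $U$ extends to time $T$ with $\|U\|_{\ell,\infty}\le C_*M\le\eps_1$.

Apply Proposition \ref{reduce} to $W$ again, now with order $\ell-1$ and the linearization about the constant state $\cE(M)$. The terms omitted from the equation are quadratic in $(W,\nabla W)$. Duhamel's formula and finite speed of propagation give $[N](n,x)\le C_*m(n-1,x)^2$. This bound includes the jump at $n=0$. Hence
\begin{equation}\label{meq}
|m-K*m|(n,x)\le C_*m(n-1,x)^2\qquad(n\le T),
\end{equation}
where $K=G+E$ is a convolution kernel on $\Lambda$ with $\int K=1$.

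\emph{Step 2: positivity.} The last inequality in \eqref{ind} gives $Gm(T,x)=(1+O(\kappa))\,m(T-1,x)$. By \eqref{temp} and \eqref{meq},
$$\frac{m(T,x)}{m(T-1,x)}=1+O(\kappa+\eta+C_*M),$$
with an implied constant independent of $C_1$. For suitable $C_1$ and small $M$, this proves the first two claims in \eqref{ind} at time $T$. It also extends \eqref{temp} to time $T$.

\emph{Step 3: the two-point inequality.} Fix $P=(T,x)$ and $|y|\le1$, and identify $y$ with $(0,y)\in\Lambda$. Put $A=m(P)\le4M$. Let $\mathsf L$ be the tangent line of the concave function $\varphi$ at $A$, and set
$$z(P')=\mathsf L(m(P'))-m(P'+y).$$
We must show that $z(P)\ge0$. For $P'\prec P$, the induction hypothesis gives $z(P')\ge(\mathsf L-\varphi)(m(P'))\ge0$. More precisely,
\begin{equation}\label{slack}
z(P')+z(P'+y)\ge c\kappa^2A^{3/2}.
\end{equation}
Indeed, if $m(P')$ or $m(P'+y)$ differs from $A$ by at least $\kappa A/8$, this follows from strict concavity. Otherwise $z(P')\ge\kappa A/2-2A^{3/2}$.

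Let $\cK=\frac12(K+K*K)$ and $\gamma=2C_1\kappa$. Convolution with $K$ preserves constants, so \eqref{temp} and \eqref{meq} give
$$|z(P')|\le CAe^{\gamma|P-P'|},\qquad|z-\cK*z|(P')\le C_*A^2e^{\gamma|P-P'|}$$
for $P'\preceq P$. Iterate $j$ times, and use Lemma \ref{powers} and \eqref{slack}:
$$
z(P)\ge c\kappa^2j^{-(d+1)/2}A^{3/2}-Ce^{-c_0j}A-C_*j\,e^{C(\gamma+\eta)j}A^2 .
$$
Choose $\kappa$ so that $C(\gamma+\eta)\le c_0/4$, and take $j=\lceil c_0^{-1}\log(1/A)\rceil$. The negative terms are then $O(C_*jA^{7/4})$. Thus $z(P)>0$ if $M$ is small.
\end{proof}

\section{The interaction estimate}\label{sec:key}

In this section $\bar U$ is either the constant $0$ or a profile as in Theorem \ref{thmA}. We assume $\|U_0\|_{\ell,\infty}\le\eps$ and $\|U_0-\bar U\|_{\ell,1}<\infty$. Extend $U$ by $\bar U$ for $t<0$; values at $t=0$ are limits from the right.

Proposition \ref{reduce} applies to each component of $W=\nabla_{t,x}U$, with the same system (E1). The only source is $N^0=\nabla_{t,x}(U-\bar U)(0)$. Put
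$$w=\chi_\sigma*u,\qquad V=(V^0,\nabla w)=\nabla_{t,x}w,\qquad\cB=\int[N](0,x)\,dx,$$
so that $\cB\le C_*\|U_0-\bar U\|_{\ell,1}$. Define
$$
\Omega(P)=C_*e^{-|n|}\!\int e^{-|x-y|}[N](0,y)\,dy,\qquad
\cW(P)=\max\Big\{\Omega(P),\sup_{P'\preceq P}e^{-|P-P'|}|V(P')|\Big\},
$$
with $C_*$ so large that $|\mathbf R|+|\nabla\mathbf R|\le\eta\Omega$. Then
\begin{equation}\label{Wtemp}
\cW(P')\le e^{|P-P'|}\cW(P)\qquad(P'\preceq P).
\end{equation}
With $K=G+E$, Proposition \ref{reduce} gives
\begin{gather}
V(P)=\int K(P,P')V(P')\,dP'+O(\eta\Omega(P)),\label{Veq}\\
|V-GV|(n,x)\le C\eta\cW(n-1,x),\qquad|\nabla V|\le C\cW,\qquad[W]\le C_*\cW .\label{Vbd}
\end{gather}

\subsection{The Chapman--Enskog relation}

\begin{lem}\label{CE}
We have $w_t+h^{-1}\dv f_*(w)=\dv J$, where, on $\Lambda$,
$$
|J-B\nabla w|+|\nabla(J-B\nabla w)|+|w_t-\dv B\nabla w|\le C\eta\cW .
$$
\end{lem}

\begin{proof}
The equation holds with $J=-h^{-1}(\chi_\sigma*f(U)-f_*(w))$. Since $f_*'=O(\eps_1)$, Poincar\'e's inequality bounds $h^{-1}(\chi_\sigma*f_*(u)-f_*(w))$ and its gradient by $C_*\eps_1[W]$. The same bound holds for $h^{-1}\dv f_*(w)$. By \eqref{normal} and the equation for $v$,
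\begin{gather*}
f^j(U)-f^j_*(u)=-b_j^T\Gamma^{-1}q(U)+O(\eps_1|q(U)|),\\
h^{-1}q(U)=\sum_kb_ku_{x_k}+\sum_kD_kv_{x_k}+hv_t+O(\eps_1|\nabla U|).
\end{gather*}
Mollify these identities. The terms $u_{x_k}$ produce $B\nabla w$. The $v$-components of $\chi_\sigma*W$ and their gradients are $O(\eta\cW)$, by \eqref{rep}. The remaining terms and their gradients are $O(C_*\eps_1[W])=O(\eta\cW)$.
\end{proof}

\subsection{Steep tails}
If $\bar U$ is a profile, let $\bar\nu$ be a unit vector parallel to $(-s,1,0,\dots,0)$. The Rankine--Hugoniot condition gives $|s|\le C\eps_1/h\le\eta$. If $\bar U=0$, let $\bar\nu=(0,1,0,\dots,0)$.

Set $p=3/2$, and let $|\cdot|_p$ be the $\ell^p$ norm in an orthonormal basis containing $\bar\nu$. The choice $p<2$ matters only for Theorem \ref{thmA}(ii) with $d=3$. Put $\nu=V/|V|_p$, and $\nu=\bar\nu$ where $V=0$. In the chosen basis, define
$$
\nu^*=(|\nu_i|^{p-1}\sgn\nu_i)_i,\qquad\Phi(\nu)=(|\nu_i|^{p/2}\sgn\nu_i)_i,\qquad\beta(\nu,\nu')=1-\nu^*\cdot\nu' .
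$$
For $|\nu|_p=|\nu'|_p=1$ we have $p\beta=\sum_i\big(|\nu'_i|^p-|\nu_i|^p-p\nu^*_i(\nu'_i-\nu_i)\big)$. By homogeneity, each summand is comparable to $|\Phi(\nu)_i-\Phi(\nu')_i|^2$. Hence
\begin{equation}\label{breg}
\beta(\nu,\nu')\asymp|\Phi(\nu)-\Phi(\nu')|^2\ge c|\nu-\nu'|^2 .
\end{equation}
The \emph{defect} is
$$
\cD(P')=|V(P')|_p\int G(P,P')\,\beta(\nu(P),\nu(P'))\,dP .
$$
Fix $0\le\phi\in C_c^\infty(B_1)$ of integral one, and let $\av(n,\cdot)=\phi*\nu(n+1,\cdot)$. By \eqref{breg},
\begin{equation}\label{osc}
|V|\big(|\nu-\av|^2+|\nabla\av|^2\big)\le C\cD .
\end{equation}
For a constant $c_1>0$, put $\psi=(|\av^0|-c_1)_+$, where the index $0$ denotes the time component. Call $P$ \emph{bad} if $|\nabla w(P)|<\frac12\cW(P)$.

\begin{lem}\label{bad}
There is $c_1>0$ such that the following holds for $\eta\le c_1$.

\textup{(a)} At every bad point,
$$
\cW(P)\le\Theta(P):=\Omega(P)+C\int_{P'\preceq P}e^{-|P-P'|}(\cD+|V|\psi^2)(P')\,dP' .
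$$
In particular, $\cW\le2|\nabla w|+\Theta$ everywhere.

\textup{(b)} If $U=\bar U$ is a profile, there are no bad points.
\end{lem}

\begin{proof}
Suppose $|V(P^*)|\ge\frac12\cW(P^*)>0$, and that either $U=\bar U$ is a profile or
\begin{equation}\label{smalldef}
\int_{|x-x^*|<1}(\cD+|V|\psi^2)(n^*,x)\,dx\le c_1\cW(P^*).
\end{equation}
We claim that, if $c_1$ is small, then
\begin{equation}\label{flat}
|V^0(P)|+|V(P)-V(P^*)|\le\tfrac1{20}|V(P^*)|\quad\text{for }n\in\{n^*,n^*+1\},\ |x-x^*|\le1 .
\end{equation}

If not, take counterexamples with $c_1\to0$. Translate so that $P^*=0$, and divide $V$ by $\cW(P^*)$. By \eqref{Wtemp}, $|V(P)|\le\cW(P)\le e^{|P|}$ for $n\le0$. By \eqref{Vbd}, a subsequence converges locally uniformly at times $0$ and $1$ to a limit $V_\infty$. The function $V_\infty(0,\cdot)$ is the convolution of $G$ with an exponentially bounded function, so it is real analytic. Also $V_\infty(1,\cdot)=G*V_\infty(0,\cdot)$ and $V_\infty(0,0)\ne0$.

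On the unit ball, $V_\infty(0,\cdot)$ takes values in a fixed line and has zero time component. For profiles this is clear, since $|s|\le c_1$. Under \eqref{smalldef} it follows from
$$
\int_{B_1}|V|\,|\nu-\av(0,0)|^2dx\le C\int_{B_1}\cD\,dx,\qquad|\nu^0|\le|\nu-\av|+\psi+c_1,
$$
and \eqref{osc}. By analyticity, $V_\infty(0,\cdot)=(0,\rho\,\xi)$ on $\RR^d$, with $\rho$ scalar and $\xi$ a fixed unit vector. The field $\rho\xi$ is a gradient, so $\nabla\rho$ is parallel to $\xi$. By Lemma \ref{CE}, $\nabla\rho\cdot B\xi=0$. Thus $\rho$ is constant, and $V_\infty$ is the same constant at both times. This contradicts the failure of \eqref{flat}, and proves the claim.

Now let $P$ be bad, with $\cW(P)>\Omega(P)$. Choose $P^*\preceq P$ such that
$$e^{-|P-P^*|}|V(P^*)|\ge0.9\,\cW(P).$$
By \eqref{Wtemp}, $|V(P^*)|\ge0.9\,\cW(P^*)$. Suppose \eqref{flat} holds at $P^*$. If $|P-P^*|<1$, it gives $|\nabla w(P)|\ge0.95\cdot0.9\,\cW(P)$, so $P$ is not bad. Otherwise move $P^*$ one unit toward $P$: in time if $n^*<n$, and in space if $n^*=n$. This gives $\cW(P)\ge e\cdot0.95\cdot0.9\,\cW(P)$, which is impossible.

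So \eqref{flat} fails at $P^*$. This proves (b), for which $\Omega=0$. In general \eqref{smalldef} must fail at $P^*$, and (a) follows from $0.9\,\cW(P)\le e^{-|P-P^*|}\cW(P^*)$.
\end{proof}

By (b), the mollified profile $\bar w=\chi_\sigma*\bar u$ has a nowhere vanishing derivative. We fix the sign of $\bar\nu$ so that $\nabla_{t,x}\bar w$ is a positive multiple of it.

\subsection{The main estimate}
Let $X=|V|_p-\bar\nu\cdot V$ if $\bar U$ is a profile, and $X=|V|_p$ if $\bar U=0$.

\begin{prop}\label{key}
If $\eta$ is small, then
$$\sup_n\int X(n,x)\,dx+\int_\Lambda(\cD+\Theta)\,dP\le C_*\cB .$$
\end{prop}

\begin{proof}
Suppose first that $U_0-\bar U$ has compact support, and fix $T\ge0$. Then $\nu-\bar\nu$, $X$ and $\psi$ have compact support in $\{n\le T\}$, and all integrals below are finite. Put
$$
I_0=\int_\Lambda\Omega\le C_*\cB,\qquad I_1=\int_{n<T}\cD,\qquad I_2=\int_{n<T}|V|\psi^2 .
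$$
Then $\int_{n<T}\Theta\le C(I_0+I_1+I_2)$.

\emph{Step 1: fast waves are controlled by the defect.} By Lemma \ref{CE}, $V^0=\dv B\nabla w+O(\eta\cW)$. Multiply by the $C^1$ function $\psi^2\sgn\av^0$ and integrate by parts in $x$. Where $\psi>0$,
$$V^0\sgn\av^0\ge|V|_p\,(c_1-|\nu-\av|).$$
Using \eqref{osc} and $\cW\le2|V|+\Theta$, we obtain
$$
I_2\le C\int_{n<T}\Big(|V|\psi\big(|\nu-\av|+|\nabla\av|\big)+\eta\cW\psi^2\Big)\le C\sqrt{I_1I_2}+C\eta(I_0+I_1+I_2).
$$
For small $\eta$ it follows that
\begin{equation}\label{I2}
I_2+\int_{n<T}\Theta\le C(I_0+I_1).
\end{equation}

\emph{Step 2: long-range differences.} For an integer $k\ge0$ and $y\in\RR^d$, let
$$
\Xi(k,y)^2=\int_{n'\le T-\max(k,1)}\cW(P')\,\big|\Phi(\nu(P'+(k,y)))-\Phi(\nu(P'))\big|^2dP' .
$$
By $\cW\le2|V|+\Theta$, \eqref{breg} and \eqref{I2},
$$\int_{|y|\le2}\Xi(1,y)^2dy\le C(I_0+I_1).$$
For $|y|,|z|\le1$, the triangle inequality and \eqref{Wtemp} give
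$$
\Xi(0,y)\le\Xi(1,z)+\sqrt e\,\Xi(1,z-y),\qquad\Xi(1,0)\le\Xi(0,z)+\sqrt e\,\Xi(1,-z).
$$
Averaging in $z$ bounds $\Xi(0,y)^2$ and $\Xi(1,0)^2$ by $C(I_0+I_1)$. Split a general shift $(k,y)$ with $k\ge1$ into spatial steps of length at most one, followed by $k$ time steps. By \eqref{Wtemp},
$$\Xi(k,y)^2\le C(k+|y|)^2e^{k+|y|}(I_0+I_1).$$
Since $|V|\le\cW$, we conclude that
\begin{equation}\label{long}
\iint_{n'<n\le T}e^{-2|P-P'|}|V(P')|_p\,\beta(\nu(P),\nu(P'))\,dP\,dP'\le C(I_0+I_1).
\end{equation}

\emph{Step 3: absorption.} Take the scalar product of \eqref{Veq} with $\nu^*(P)-\bar\nu$, or with $\nu^*(P)$ if $\bar U=0$:
$$
X(P)=\int K(P,P')\Big(X(P')-|V(P')|_p\,\beta(\nu(P),\nu(P'))\Big)dP'+O(\Omega(P)).
$$
Integrate in $x$ and sum over $n\le T$. Because $\int K((n,x),P')\,dx=1_{n=n'+1}$, the terms in $X$ telescope. In the terms containing $\beta$, the part $G$ of $K$ gives exactly $I_1$, and the part $E$ is bounded by $\eta$ times \eqref{long}. Hence
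$$
\int X(T,x)\,dx+I_1\le C\eta(I_0+I_1)+CI_0 .
$$
For small $\eta$ this, with \eqref{I2}, proves the estimate.

For general data, cut off $U_0-\bar U$ at radius $R\to\infty$. The corresponding values of $\cB$ converge, and the solutions eventually agree with $U$ on each compact set. Fatou's lemma then bounds the integrals of $X$, $\cD$ and $|V|\psi^2$, and hence that of $\Theta$.
\end{proof}

\begin{prop}\label{limits}
Let $U_j$ be solutions as above, and let $P_j=(n_j,x_j)$ with $n_j\to\infty$. Suppose $\int_{|P-P_j|\le L}(\cD_j+\Theta_j)\to0$ for every $L$. Then a subsequence of the translates $U_j(P_j+\cdot)$ converges in $C^1_{loc}(\RR^{1+d})$ to a constant equilibrium or a profile.
\end{prop}

\begin{proof}
By Proposition \ref{amp} and the equation, the translates are bounded in $C^2$. A subsequence converges to an entire solution $U^\infty$ bounded by $\eps_1$. From $\cW\le2|\nabla w|+\Theta$ we get
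$$e^{-|P-P'|}|V^\infty(P')|\le2|\nabla w^\infty(P)|\qquad(P'\preceq P).$$
So if $V^\infty\neq0$ at one point, then $\nabla w^\infty$ vanishes nowhere at that time or at any later integer time. Since $\cD_j\to0$ and $G>0$, the direction $\nu^\infty$ is the same at all those points. Thus $V^\infty=\rho\,\nu^\infty$ on $\Lambda$, with $\rho\ge0$ and $\nu^\infty$ a constant vector with nonzero spatial part.

A derivative of $U^\infty$ in a direction orthogonal to $\nu^\infty$ is a bounded entire solution of (E1) with $m=0$. By \eqref{slave} it vanishes at integer times, hence at all times. So $U^\infty$ is a planar traveling wave, and it is constant if $\rho\equiv0$. Otherwise $w^\infty$ is monotone and bounded, with distinct limits, and $V^\infty\to0$ at both ends. By \eqref{slave}, $\nabla_{t,x}U^\infty\to0$ there, so the end states are equilibria.
\end{proof}

\section{Nonlinear stability and asymptotic behavior}

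For a solution depending only on $x_1-st$, the \emph{flux} $h^{-1}f^1(U)-su$ is constant.

\begin{lem}\label{unique}
Let $U^1$ and $U^2$ be solutions depending only on $x_1-st$ and bounded by $\eps_1$, with $|s|\le C\eps_1/h$. If their fluxes agree and $w^1=w^2$ at one point, then $U^1=U^2$.
\end{lem}

\begin{proof}
Let $W=(y,Z)=U^1-U^2$ and $m=w^1-w^2$, viewed as functions of $z=x_1-st$. We may assume $m(0)=0$. Put $\mu=\sup e^{-|z|}|m(z)|$. Proposition \ref{reduce} for (E2) gives
$$|\nabla\chi_\sigma*Z|\le C\eta\mu e^{|z|},\qquad[W]\le C_*\mu e^{|z|}.$$
By the equality of fluxes and the equation for $v$,
$$
h^{-1}b_1^TZ=O(C_*\eps_1|W|),\qquad h^{-1}\Gamma Z=-b_1y'-D_1Z'+O\big(C_*\eps_1(|W|+|W'|)\big).
$$
Multiply the second identity by $b_1^T\Gamma^{-1}$ and mollify. Since $B_{11}>0$, we find $|m'|\le C\eta\mu e^{|z|}$. Integrating from $0$ gives $\mu\le C\eta\mu$. Hence $\mu=0$, and $W=0$.
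\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Global existence is Proposition \ref{amp}. Assume $u_-<u_+$; the other case is symmetric. At each fixed time, $U-\bar U\to0$ at spatial infinity, by finite speed of propagation and continuous dependence. Let $V_\perp$ be the part of $V$ orthogonal to $\bar\nu$. Since $X=|V|_p\,\beta(\bar\nu,\nu)$, \eqref{breg} gives
\begin{equation}\label{exc}
|V_\perp|^p\le C|V|^{p-1}X,\qquad w_{x_1}\ge c|V|-CX .
\end{equation}

\emph{Step 1: every limit is $U_\pm$ or a translate of $\bar U$.} Let $P_j=(n_j,x_j)$ with $n_j\to\infty$. By Propositions \ref{key} and \ref{limits}, a subsequence of the translates converges to a constant or a profile $U^\infty$. By Fatou's lemma, $\int X^\infty(0,x)\,dx<\infty$. Since $d\ge2$, $X^\infty$ is invariant under translation in some spatial direction, and so it vanishes. Thus $U^\infty$ depends only on $x_1-st$.

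Let $\cF=\chi_\sigma*(h^{-1}f^1(U)-su)$. As $x_1\to-\infty$, it tends to the flux $\bar\cF$ of $\bar U$. The conservation law gives
$$\cF_{x_1}=-(w_t+sw_{x_1})-h^{-1}\sum_{i\ge2}\chi_\sigma*f^i(U)_{x_i}.$$
Only derivatives orthogonal to $\bar\nu$ occur on the right. By \eqref{slave},
$$
|\cF_{x_1}(P)|\le C_*|V_\perp(P)|+C_*\int_{P'\prec P}e^{-2|P-P'|}|V_\perp(P')|\,dP'+C_*\Omega(P).
$$
By \eqref{exc}, $|V_\perp|\le\mu|V|+C_\mu X$ for every $\mu>0$. Moreover, on every line parallel to the $x_1$-axis,
$$
\int|V|\,dx_1\le C+C\int X\,dx_1,\qquad\operatorname{dist}(w,[u_-,u_+])\le C\int X\,dx_1 .
$$
Average over $\tilde x$ in a ball of radius $R$, and use Proposition \ref{key}. At any integer time and any $x_1$, the averages of $|\cF-\bar\cF|$ and of $\operatorname{dist}(w,[u_-,u_+])$ are at most
$$C_*\mu+C_*C_\mu\cB R^{1-d}.$$
Let $j\to\infty$, then $R\to\infty$, then $\mu\to0$. It follows that $U^\infty$ has flux $\bar\cF$ and that $w^\infty\in[u_-,u_+]$. Thus $w^\infty(0,0)$ is $u_\pm$ or a value of $\bar w$. Lemma \ref{unique} proves the claim. Since the convergence is locally uniform in time, the claim also holds along noninteger times.

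\emph{Step 2: the front.} By Step 1, for large $t$ we have $w_{x_1}>0$ wherever $w=\bar w(0)$. Each line parallel to the $x_1$-axis therefore contains exactly one such point, which we call $x_1=st+\delta(\tilde x,t)$. The implicit function theorem and Step 1 show that $\delta$ is $C^1$ and that $\nabla_{t,\tilde x}\delta\to0$ uniformly.

Take any points with $t_j\to\infty$, and let $z_j$ be the corresponding values of $x_1-st-\delta$. Pass to a subsequence. If $z_j$ converges, the limit in Step 1 is the translate of $\bar U$ with the same crossing point. If $z_j\to\pm\infty$, the limit cannot be a translate of $\bar U$, since that would produce a second crossing. The sign of $w-\bar w(0)$ then identifies it as $U_\pm$. In both cases $U-\bar U(z_j)\to0$ at the chosen points. This proves (i).

\emph{Step 3: $d\ge3$.} Now $p<d-1$. Let $p^*$ be the Sobolev exponent of $p$ in $\RR^{d-1}$. Apply Sobolev's inequality on each hyperplane $x_1=\text{const}$, and use \eqref{exc}:
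$$
\int|(w-\bar w)(n,x_1,\cdot)|^p_{L^{p^*}}dx_1\le C\int|\nabla_{\tilde x}w(n,x)|^pdx\le C_*\cB .
$$
Any limit of $w-\bar w$ along points $P_j$ as in Step 1 is independent of $\tilde x$, so it vanishes by Fatou's lemma. The limits of $U$ and $\bar U$ then coincide, by Lemma \ref{unique}. Hence $U-\bar U\to0$ uniformly.

Finally, suppose the last assertion of (ii) fails. There are then solutions with $\|U_0-\bar U\|_{\ell,1}\to0$, and points at which $|U-\bar U|$ stays bounded below. The times tend to infinity, by continuous dependence. Since $\cB\to0$, Steps 1 and 3 apply to this sequence of solutions and give a contradiction.
\end{proof}

\section{Shock layers for small relaxation time}

\begin{proof}[Proof of Theorem \ref{thmB}]
We use Section \ref{sec:key} with $\bar U=0$, so that $\cB$ is comparable to $\cV(0)$. We first work in the diffusive variables with $\tau=1$.

(i) At integer times, \eqref{Vbd}, Lemma \ref{bad} and Proposition \ref{key} give
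$$\cV(n)\le C_*\int\cW(n,x)\,dx\le C_*\int(2|V|+\Theta)(n,x)\,dx\le C_*\cV(0).$$
Intermediate times follow from the local energy estimate for (E1).

(ii) By Proposition \ref{limits}, there is $L=L(R,\mu)$ with the following property. If $P=(n,x)$, $n\ge L$ and
$$\int_{|P'-P|\le L}(\cD+\Theta)\,dP'\le1/L,$$
then $(t,x)\notin\Sigma$ for $n\le t\le n+1$. By Chebyshev's inequality and Proposition \ref{key}, the part of $\Sigma$ with $t\ge L+1$ has measure at most $C(R,\mu)\cV(0)$.

For $t\le L+1$, the local energy estimate bounds $|\nabla_{t,x}U|$ on the ball about $(t,x)$ by
$$C(R,\mu)\int_{|y-x|\le C(R,\mu)}[W](0,y)\,dy .$$
Where this is small enough, $U$ is within $\mu$ of an equilibrium on the ball, because $|q(U)|\le C_*|\nabla_{t,x}U|$. Chebyshev's inequality again gives the bound $C(R,\mu)\cV(0)$.

(iii) By (i) and Proposition \ref{amp}, we may restart Section \ref{sec:key} at any time $t_0\in[0,1)$, with uniform constants. This defines $\cW$ and $\Theta$ on each lattice $(t_0+\ZZ)\times\RR^d$. By Lemma \ref{CE}, $|J|+|\nabla J|\le C\cW$, and $J\cdot\nabla w\ge0$ at all points that are not bad.

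Let $\mathcal Z_t=\{x:J\cdot\nabla w<0\}$ and $\lambda(t,x)=(1-\operatorname{dist}(x,\mathcal Z_t))_+$. Where $\lambda>0$, we have $\cW\le C\Theta$, by Lemma \ref{bad} and \eqref{Wtemp}. Put $J_1=(1-\lambda)J$ and $S=\dv(\lambda J)$. Summing over each lattice and integrating in $t_0$, we obtain
$$
J_1\cdot\nabla w\ge0,\qquad\sup_t|J_1(t)|_{L^1}+\int_0^\infty|S(t)|_{L^1}dt\le C_*\cV(0).
$$
For every constant $k$, it follows that
$$
\partial_t|w-k|+h^{-1}\dv\big(\sgn(w-k)(f_*(w)-f_*(k))\big)\le\dv\big(\sgn(w-k)J_1\big)+|S| .
$$
Let $\phi_\rho=\rho^{-d}\phi(\cdot/\rho)$. Kru\v zhkov's doubling of variables, in the form of \cite{Ku,BP}, gives
$$
\frac d{dt}\iint|w(t,x)-u^0(t,y)|\,\phi_\rho(x-y)\,dx\,dy\le C\rho^{-1}|J_1(t)|_{L^1}+|S(t)|_{L^1}.
$$
The total variation of $u^0(t)$, the norm $|w(0)-u(0)|_{L^1}$, and $|U(t)-\cE(w(t))|_{L^1}$ are all at most $C_*\cV(0)$. Therefore
$$|U(t)-\cE(u^0(t))|_{L^1}\le C_*(1+\rho+t/\rho)\,\cV(0),$$
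and we take $\rho=\sqrt t$.

Restoring $\tau$ multiplies $\cV$ by $\tau^{d-1}$, spatial $L^1$ norms by $\tau^d$, and space-time measure by $\tau^{d+1}$. This gives the stated powers of $\tau$.
\end{proof}

\appendix
\section{The Fourier symbol}

Let $\mathcal P(\zeta)=dQ(0)-i\sum\zeta_jA^j(0)$, in the unscaled variables.

\begin{lem}\label{symbol}
Let $h$ be small, $\xi\in\RR^d$, $|\omega|\le2$ and $\zeta=\xi+ih\omega$. Then $|e^{t\mathcal P(\zeta)}|\le C$ for $0\le t\le h^{-2}$, and
$$|e^{t\mathcal P(\zeta)}-e^{-t\zeta\cdot B\zeta}\Pi|\le Ch\qquad(h^{-2}/2\le t\le h^{-2}).$$
\end{lem}

\begin{proof}
By \eqref{normal}, zero is a simple eigenvalue of $\mathcal P(0)$, and the other eigenvalues have negative real part. For $|\xi|\le\theta$, with $\theta$ small, it continues to an eigenvalue $-\zeta\cdot B\zeta+O(|\zeta|^3)$ with projection $\Pi+O(|\zeta|)$. The complementary part decays like $e^{-ct}$. This gives the first bound, and bounds the difference by
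$$C(|\zeta|+t|\zeta|^3)e^{-ct|\xi|^2}+Ce^{-ct}\le Ch .$$

For real $\xi$, differentiate the functional
$$|y|^2+|Z|^2+\theta'(1+|\xi|^2)^{-1}\Re\Big(iy\,\bar Z\cdot\sum_j\xi_jb_j\Big),$$
with $\theta'$ small, along $(y,Z)'=\mathcal P(\xi)(y,Z)$. As in \cite{SK}, this gives $|e^{t\mathcal P(\xi)}|\le Ce^{-ct|\xi|^2/(1+|\xi|^2)}$. For $|\xi|\ge\theta$, the decay is uniformly exponential, and it persists under the $O(h)$ perturbation $\mathcal P(\zeta)-\mathcal P(\xi)$.
\end{proof}

\section{Convolution powers}

The following lemma is a local limit theorem with large deviations, proved by the classical saddle point method.

\begin{lem}\label{powers}
Let $K=G+E$ be a real convolution kernel on $\Lambda$, supported in $n\ge1$, with $\int K=1$ and $|E(P)|\le\eta e^{-2|P|}$. Let $\cK=\frac12(K+K*K)$ and $\bar P=\int P\,\cK(P)\,dP$. There are $c_0,c,C>0$ such that, for all sufficiently small $\eta,\gamma\ge0$,
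\begin{gather*}
\int|\cK^{*j}|e^{\gamma|P|}dP\le e^{C(\gamma+\eta)j}\qquad(j\ge1),\\
\int(\cK^{*j})_-\,e^{\gamma|P|}dP\le Ce^{-c_0j}\qquad(j\ge C),\\
\cK^{*j}(P)\ge c\,j^{-(d+1)/2}\qquad(j\ge C,\ |P-j\bar P|\le3).
\end{gather*}
\end{lem}

\begin{proof}
The kernel $\cK$ differs from the probability density $\cK_0=\frac12(G+G*G)$ by $O(\eta e^{-3|P|/2})$. This gives the first bound.

Let $\hat\cK(\zeta)=\int e^{\zeta\cdot P}\cK(P)\,dP$. For $\zeta=(\zeta_0,\zeta')$ we have $\hat\cK_0=\frac12(e^a+e^{2a})$, where $a=\zeta_0+\zeta'\cdot B\zeta'$. The Hessian of $\log\hat\cK_0$ at $0$ is positive definite. For $\omega\in[-\pi,\pi]\times\RR^d$ outside any neighborhood of $0$, $\sup|\hat\cK_0(i\omega)|<1$. Hence, for small real $\zeta$ and small $\eta$,
$$|\hat\cK(\zeta+i\omega)|\le\hat\cK(\zeta)\,e^{-c\min(|\omega|^2,1)} .$$
By Plancherel's theorem, $\hat\cK(\zeta+i\,\cdot)$ is also bounded in $L^2$.

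There is a fixed $c_2>0$ such that, if $|P-j\bar P|\le c_2j$, we can solve $\nabla\log\hat\cK(\zeta)=P/j$ with $\zeta$ real and $|\zeta|\le C|P/j-\bar P|$. Fourier inversion gives
$$
\cK^{*j}(P)=\frac{e^{-\zeta\cdot P}\hat\cK(\zeta)^j}{(2\pi)^{d+1}}\int e^{-i\omega\cdot P}\Big(\frac{\hat\cK(\zeta+i\omega)}{\hat\cK(\zeta)}\Big)^jd\omega .
$$
The linear term of the phase vanishes. After the substitution $\omega\to\omega/\sqrt j$, the integral is $j^{-(d+1)/2}$ times a positive Gaussian integral plus $o(1)$, uniformly. So $\cK^{*j}>0$ in this region for $j\ge C$. If $|P-j\bar P|\le3$, then $\zeta=O(1/j)$ and the prefactor is bounded below. This gives the third bound.

Finally, for small real $\zeta$,
$$\int|\cK|\,e^{\zeta\cdot(P-\bar P)+\gamma|P|}dP\le e^{C(|\zeta|^2+\gamma+\eta)} .$$
Take $\zeta$ to be a small fixed multiple of plus or minus each coordinate vector. Chebyshev's inequality then bounds the integral of $|\cK^{*j}|e^{\gamma|P|}$ over $|P-j\bar P|>c_2j$ by $Ce^{-c_0j}$, provided $\gamma$ and $\eta$ are small. This gives the second bound.
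\end{proof}

\end{document}
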